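\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{theorema}{Theorem~A}
\newtheorem*{theoremb}{Theorem~B}
\newtheorem*{theoremc}{Theorem~C}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{casea}{Case~A}
\newtheorem*{caseb}{Case~B}
\newtheorem*{caseone}{Case~1}
\newtheorem*{casetwo}{Case~2}

\def\eps{\varepsilon}
\def\dd{\,\mathrm{d}}
\def\Rr{\mathbb{R}}
\def\Zz{\mathbb{Z}}
\def\GGG{\mathcal{G}}
\def\KKK{\mathcal{K}}
\def\OOO{\mathcal{O}}
\def\SSS{\mathcal{S}}
\def\XXX{\mathcal{X}}
\def\SL{\mathrm{SL}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Superdensity and uniformity of wave fronts]
{Superdensity and uniformity of wave fronts\\ in non-integrable flat systems}
\author{Claude}
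\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every finite polysquare translation surface, and on every branched cover of a flat torus, the wave front issuing from any point becomes uniformly distributed as its radius grows, with no exceptional radii. The sheets of the cover are shared evenly already at the shortest possible scale. For an arbitrary translation surface and point, we obtain uniform distribution after every affine deformation outside a set of Hausdorff dimension at most~$1$.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}\label{sec1}

Consider a point $x$ on a compact connected translation surface~$\SSS$, and let particles leave $x$ at the same moment in all directions with unit speed. The directions at $x$ form a circle~$\Theta$, whose length is $2\pi$ at a regular point and a multiple of $2\pi$ at a singular point. We write $v_\theta=(\sin\theta,\cos\theta)$, and denote by $x+Rv_\theta$ the position at time $R$ of the particle with direction~$\theta$. We ignore the countably many particles that run into a singular point. The positions at time $R$ make up the \textit{wave front}, or circle, of radius~$R$.

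We say that the wave fronts from $x$ are \textit{uniformly distributed} if
\begin{equation}\label{eq1.1}
\lim_{R\to\infty}\frac{1}{|I|}\int_I f(x+Rv_\theta)\dd\theta=\int_\SSS f\dd\lambda
\end{equation}
for every continuous function $f$ and every interval $I\subset\Theta$, where $\lambda$ is normalized area. By the theorem of Kerckhoff, Masur and Smillie~\cite{KMS}, almost every individual particle is uniformly distributed. That statement involves an average over time, whereas \eqref{eq1.1} concerns single instants. Our aim is to prove \eqref{eq1.1} on non-integrable surfaces, with $R$ tending to infinity through all real values.

The integrable case is classical.

\begin{theorema}
On a flat torus $\Rr^2/\Gamma$, the wave fronts from any point are uniformly distributed.
\end{theorema}

Indeed, it is enough to test characters. If $n$ is a non-zero vector of the dual lattice, then van der Corput's lemma shows that the integral of $e^{2\pi iRn\cdot v_\theta}$ over $I$ is $O(R^{-1/2})$.

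This argument needs the front to be an unbroken curve. On a non-integrable surface, the front is cut whenever it passes a singular point. At time $R$ it consists of about $R^2$ pieces of typical length $1/R$, and we have to rule out that these pieces gather unevenly at some rare instants.

The closest earlier work is that of Chaika and Hubert~\cite{CH}. They proved that on typical translation surfaces circle averages converge once a set of radii of density zero is removed, and observed that even the density of a sequence of circles had been known only in a few examples. Kang and Knill~\cite{KK} proved that wave fronts become dense on the surface of a cube. As far as we know, the limit \eqref{eq1.1} through all radii has been open on every non-integrable surface.

A \textit{torus cover} is a connected finite branched cover $\pi:\SSS\to\Rr^2/\Gamma$, with the translation structure lifted from the torus. Every finite polysquare translation surface is a torus cover, but we allow the branch points to be in any position.

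\begin{thm}\label{thm1}
On any torus cover, in particular on any finite polysquare translation surface, the wave fronts from every point are uniformly distributed.
\end{thm}

By unfolding, the same holds for billiards in any polygon made up of unit squares, and for geodesics on the surface of a cube.

We deduce Theorem~\ref{thm1} from a statement on the microscopic scale. We may assume that $\Gamma$ has covolume~$1$ and that $\pi(x)=0$. Let $p_0=0,p_1,\ldots,p_k$ be distinct points of the torus which include all the branch points, and let $\Lambda\subset\Rr^2$ be the set of their preimages. We call the cover \textit{reduced} if its pull-back to $\Rr^2\setminus\Lambda$ is connected. Equivalently, the monodromies of the loops round the marked points generate a transitive group. Every torus cover becomes reduced when the torus is replaced by the largest intermediate unbranched cover. We assume that this has been done, and denote the degree by~$b$.

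Let $J\subset\Theta$ be a short interval. If the planar arc $\{Rv_\theta:\theta\in J\}$ avoids~$\Lambda$, then it has $b$ lifts to~$\SSS$, and for each $\theta\in J$ exactly one of these lifts is at $x+Rv_\theta$ when its parameter is~$\theta$. Let the \textit{visiting time} $V_j(R;J)$ be the measure of the set of $\theta\in J$ for which this is the $j$-th lift. The expected value is $|J|/b$. If $|J|=C/R^2$, so that the arc has length $C/R$, and if $C$ is small, then most such arcs are not cut at all, and one lift receives everything. Thus we cannot hope for uniformity unless $C$ is large. This necessary condition is also sufficient.

\begin{thm}\label{thm2}
Let $\SSS$ be a reduced torus cover of degree~$b$, and let $x\in\SSS$. For every $\eps>0$, there is a threshold $C_\eps=C_\eps(\SSS;x)$ with the following property. Let $C\ge C_\eps$, and let $R$ be sufficiently large in terms of $C$ and~$\eps$. Then for all $\theta\in\Theta$ outside a set of measure less than~$\eps$, the arc corresponding to $J=[\theta,\theta+C/R^2]$ avoids~$\Lambda$, and
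\begin{equation}\label{eq1.2}
\left|V_j(R;J)-\frac{|J|}{b}\right|<\eps\frac{|J|}{b},
\quad j=1,\ldots,b.
\end{equation}
\end{thm}

This is an analogue for wave fronts of the \textit{super-micro-uniformity} that Beck and Chen~\cite{BC} established for a single geodesic, and one step of the proof adapts their use of superdensity. They transport one microscopic test interval to another, and use \textit{superdensity} to know that the transport reaches its target within a time inversely proportional to the size of the intervals. A persistent imbalance then forces a change of density by a fixed amount on passing to another scale, and this cannot go on for ever. Our treatment of the mean square discrepancy of short arcs resembles this scheme. The main ingredient is a comparison between two fronts of slightly different radii, in the spirit of the Mautner phenomenon. The use of splitting at singular points is also related to the method of Beck, Chen and Yang~\cite{BCY}.

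For surfaces which are not torus covers, we remove the exceptional radii by a different argument, at the price of excluding a small set of surfaces. Note that for $A\in\SL_2(\Rr)$, the validity of \eqref{eq1.1} on the deformed surface $A\SSS$ depends only on the quadratic form $A^TA$. These forms make up a hyperbolic plane.

\begin{thm}\label{thm3}
Let $\SSS$ be any compact connected translation surface, and let $x\in\SSS$. The forms $A^TA$, $A\in\SL_2(\Rr)$, for which the wave fronts from $x$ on $A\SSS$ are not uniformly distributed make up a set of Hausdorff dimension at most~$1$.
\end{thm}

By Fubini's theorem, it follows that on almost every surface of any stratum, the wave fronts from almost every point, and from every singular point, are uniformly distributed. We do not settle the question for a prescribed surface which is not a torus cover, such as the regular octagon surface, and we give no rate of convergence.

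Sections \ref{sec2}--\ref{sec6} contain the proofs of Theorems \ref{thm1} and~\ref{thm2}, and Section~\ref{sec7} that of Theorem~\ref{thm3}. For the first two theorems we need one deep result. Let
\begin{displaymath}
\XXX=\bigl(\SL_2(\Rr)\ltimes(\Rr^2)^k\bigr)/\bigl(\SL_2(\Zz)\ltimes(\Zz^2)^k\bigr)
\end{displaymath}
be the space of \textit{configurations}, each consisting of a lattice $\Gamma$ of covolume~$1$ and points $p_1,\ldots,p_k\in\Rr^2/\Gamma$. We always add the point $p_0=0$, and write $\Lambda$ for the corresponding periodic subset of the plane. For $t>0$ and $s\in\Rr$, put
\begin{displaymath}
g_t(X,Y)=(tX,Y/t)
\quad\mbox{and}\quad
u_s(X,Y)=(X-sY,Y),
\end{displaymath}
and let $r_\theta$ be the rotation taking $v_\theta$ to $(0,1)$. The following combines Ratner's orbit closure theorem~\cite{Ra} with a theorem of Shah~\cite{Sh}. It was applied to branched covers by Eskin, Marklof and Morris~\cite{EMM}.

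\begin{theoremb}
For every $y_0\in\XXX$, the closure of $\SL_2(\Rr)y_0$ is a closed orbit of a connected Lie subgroup containing $\SL_2(\Rr)$, and carries a probability measure $\mu$ invariant under this subgroup. For every bounded continuous function $\varphi$ on~$\XXX$,
\begin{displaymath}
\lim_{R\to\infty}\frac{1}{2\pi}\int_0^{2\pi}\varphi(g_Rr_\theta y_0)\dd\theta=\int_\XXX\varphi\dd\mu.
\end{displaymath}
\end{theoremb}

\section{The microscopic picture}\label{sec2}

Let $y_0$ be the configuration underlying our reduced cover~$\SSS$, and let $\mu$ be the measure given by Theorem~B. We may assume that $b\ge2$. The reason for using the maps $g_Rr_\theta$ is the identity
\begin{equation}\label{eq2.1}
g_Rr_\theta\bigl(Rv_{\theta+s/R^2}\bigr)=\left(R^2\sin\frac{s}{R^2},\cos\frac{s}{R^2}\right).
\end{equation}
As $R\to\infty$, the right hand side tends to $(s,1)$, uniformly for bounded~$s$. Thus the arc in Theorem~\ref{thm2} turns into the horizontal segment $[0,C]\times\{1\}$, and the configuration turns into a random one with distribution~$\mu$. We work in this limiting picture until Section~\ref{sec6}.

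Let $\XXX^*\subset\XXX$ be the open set where $p_0,\ldots,p_k$ are distinct.

\begin{lem}\label{lem1}
Let $s\in\Rr$ and $\ell>0$. Then $\mu$-almost every configuration lies in~$\XXX^*$, has no two points of $\Lambda$ on a common horizontal or vertical line, and has no point of $\Lambda\setminus\{0\}$ on either of the lines $X=sY$ and $Y=\ell$.
\end{lem}

\begin{proof}
The condition $p_i=p_j$, where $i\ne j$, defines a closed analytic submanifold of $\XXX$ which does not contain~$y_0$. The measure $\mu$ is smooth on a connected analytic submanifold containing~$y_0$. Hence $\mu(\XXX^*)=1$.

For a given configuration, the set $\Lambda$ is countable. Therefore only countably many of its rotations violate the conditions on horizontal and vertical lines and on the line $X=sY$, and only countably many of its images under the maps $g_t$ meet the line $Y=\ell$. The assertions follow from the invariance of $\mu$ and Fubini's theorem.
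\end{proof}

Given $y\in\XXX^*$, a \textit{labelled cover} over $y$ is a reduced cover of degree $b$ of the corresponding torus, unbranched outside $p_0,\ldots,p_k$, together with a numbering of its $b$ sheets over a small open upper half-disc centred at the origin. Up to isomorphism there are finitely many labelled covers over~$y$, and their number $N_0$ does not depend on~$y$. They form a covering space $\Omega\to\XXX^*$ of degree~$N_0$. Let $\nu$ be the probability measure on $\Omega$ which projects to $\mu$ and is uniform on the fibres. Since $g_t$ and $u_s$ preserve the upper half-plane, they act on~$\Omega$, and they preserve~$\nu$.

For $\omega\in\Omega$, $\ell>0$ and $s\in\Rr$, consider the triangular path
\begin{displaymath}
(0,0)\longrightarrow(s\ell,\ell)\longrightarrow(0,\ell)\longrightarrow(0,0).
\end{displaymath}
By Lemma~\ref{lem1}, for almost every $\omega$ it meets $\Lambda$ only at its endpoints. Its lift starting in sheet $j$ then returns in some sheet~$j'$. We denote by $h(\omega;\ell,s)$ the permutation matrix that takes the $j$-th coordinate vector to the $j'$-th for every~$j$. Joining two adjacent triangles, and rescaling a triangle, we obtain respectively
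\begin{align}
h(\omega;\ell,s+s')&=h(\omega;\ell,s)\,h(u_s\omega;\ell,s'),\label{eq2.2}\\
h(\omega;\ell,s)&=h(g_\ell\omega;1,\ell^2s),\label{eq2.3}
\end{align}
for almost every~$\omega$.

Let $U$ be the $b\times b$ matrix with all entries equal to~$1/b$, and put
\begin{equation}\label{eq2.4}
F_{\ell,C}(\omega)=\frac{1}{C}\int_0^Ch(\omega;\ell,s)\dd s-U.
\end{equation}
The $j$-th column of this matrix records how far the rays from sheet $j$ are from being evenly shared among the $b$ lifts of the segment $[0,C\ell]\times\{\ell\}$. Every column has sum zero.

For a matrix $F$, let $|F|^2$ denote the sum of the squares of its entries. For a matrix valued function $F$ on~$\Omega$, let $\|F\|^2=\int|F|^2\dd\nu$. Note that $|F_{\ell,C}(\omega)|^2\le b$. We define the \textit{mean square discrepancy} and its extremal value by
\begin{displaymath}
\beta(C)=\|F_{1,C}\|^2
\quad\mbox{and}\quad
\beta^*=\limsup_{C\to\infty}\beta(C).
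\end{displaymath}
In view of \eqref{eq2.3} and the invariance of~$\nu$, we have
\begin{equation}\label{eq2.5}
\|F_{\ell,C}\|^2=\beta(C\ell^2).
\end{equation}
Thus fronts of all heights $\ell$ have the same extremal value.

There are two possibilities.

\begin{casea}
We have $\beta^*=0$.
\end{casea}

\begin{caseb}
We have $\beta^*>0$.
\end{caseb}

Case~A leads to Theorems \ref{thm1} and~\ref{thm2} in Section~\ref{sec6}. In the next three sections we show that Case~B cannot occur.

The idea is as follows. Suppose that long arcs favour certain sheets. If the favoured sheets change as we move along the front, then longer arcs have a smaller discrepancy. So once $\beta(C)$ is close to~$\beta^*$, the favoured sheets must stay the same, however far we move. This applies to the front at height~$1$, and also to a front at a slightly greater height. The two fronts begin by favouring the same sheets, but after a long distance they have passed on opposite sides of many singular points. Superdensity ensures that these singular points connect all the sheets with one another, so the two fronts cannot both keep their preference.

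\section{Transport along a front: density decrease}\label{sec3}

For a matrix valued function $F$ on~$\Omega$, define its \textit{transport} by
\begin{displaymath}
(T_{\ell,s}F)(\omega)=h(\omega;\ell,s)F(u_s\omega).
\end{displaymath}
Each $T_{\ell,s}$ preserves the norm $\|\cdot\|$, and \eqref{eq2.2} gives $T_{\ell,s}T_{\ell,s'}=T_{\ell,s+s'}$. Let $E$ be the constant function equal to the identity matrix minus~$U$. Since $hU=U$ for every permutation matrix~$h$, we can rewrite \eqref{eq2.4} as
\begin{equation}\label{eq3.1}
F_{\ell,C}=M_CE,
\quad\mbox{where}\quad
M_C=\frac{1}{C}\int_0^CT_{\ell,t}\dd t.
\end{equation}

The next lemma says that any change caused by transport produces a decrease of the discrepancy at larger scales. Its proof is the familiar convexity argument behind the mean ergodic theorem.

\begin{lem}\label{lem2}
For all $C>0$, $\ell>0$ and $s\in\Rr$, we have
\begin{equation}\label{eq3.2}
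\beta^*\le\beta(C\ell^2)-\frac{1}{4}\|T_{\ell,s}F_{\ell,C}-F_{\ell,C}\|^2.
\end{equation}
In particular, $\beta(C)\ge\beta^*$ for every $C>0$.
\end{lem}

\begin{proof}
Write $F=F_{\ell,C}$ and $H=(F+T_{\ell,s}F)/2$. By \eqref{eq3.1}, the function $H$ is an average of functions $T_{\ell,t}E$ with $|t|\le C+|s|$. For every $C'>0$, we have
\begin{displaymath}
\|M_{C'}T_{\ell,t}E-M_{C'}E\|\le\frac{2|t|}{C'}\|E\|.
\end{displaymath}
The operator $M_{C'}$ does not increase norms. Hence
\begin{displaymath}
\|H\|\ge\|M_{C'}H\|\ge\|F_{\ell,C'}\|-\frac{2(C+|s|)}{C'}\|E\|.
\end{displaymath}
Letting $C'\to\infty$ and using \eqref{eq2.5}, we obtain $\|H\|^2\ge\beta^*$. On the other hand, the parallelogram law gives
\begin{displaymath}
\|H\|^2=\|F\|^2-\frac{1}{4}\|T_{\ell,s}F-F\|^2,
\end{displaymath}
and \eqref{eq3.2} follows from \eqref{eq2.5}.
\end{proof}

It is important that $s$ is unrestricted in \eqref{eq3.2}.

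\section{Transport between two fronts: superdensity}\label{sec4}

We need superdensity only at one scale at a time, and only for most configurations. The following lemma provides it at unit scale, and the maps $g_t$ will carry it to any other scale.

\begin{lem}\label{lem3}
For every $\eta>0$, there exist a real number $K>0$, an integer $m\ge1$ and a set $\GGG\subset\XXX^*$ with $\mu(\GGG)>1-\eta$, such that every $y\in\GGG$ has the following properties.

\emph{(i)} If the heights of two distinct points of $\Lambda$ differ by at most~$1$, then their $X$-coordinates differ by more than $2K/m$.

\emph{(ii)} For every labelled cover over~$y$, and every open rectangle $\Pi\subset\Rr^2$ with horizontal side $K$ and vertical side~$1$, the pull-back of the cover to $\Pi\setminus\Lambda$ is connected.
\end{lem}

\begin{proof}
By Lemma~\ref{lem1}, we need only consider $y\in\XXX^*$ for which no two points of $\Lambda$ lie on a common horizontal or vertical line. We first show that (ii) holds for such a $y$ if $K$ is large enough in terms of~$y$.

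Fix one of the finitely many labelled covers over~$y$. Let $G$ be its monodromy group, and let $\widetilde\SSS$ be the associated connected regular cover with deck group~$G$. Let $Z\subset\widetilde\SSS$ be the finite set of points above $p_0,\ldots,p_k$. The stabilizers of the points of $Z$ generate the normal subgroup $G_0$ generated by the monodromies round the marked points. Since the cover is reduced, $G_0$ is transitive on the $b$ sheets.

For each $z\in Z$, choose an open vertical segment $I_z$ of length less than $1/4$ which ends at $z$ from below and contains no point of~$Z$. No horizontal segment joins two points of~$Z$, distinct or not, so the horizontal flow on $\widetilde\SSS$ is minimal; see~\cite{MT}. In particular, the first return times to $I_z$ are bounded, and the flow from $I_z$ sweeps out the whole surface. Hence there is $K$ such that every open horizontal segment of length $K$ in $\widetilde\SSS\setminus Z$ crosses all the segments~$I_z$.

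Now let $\Pi$ be a rectangle as in~(ii). Choose a horizontal segment across $\Pi$ which avoids $\Lambda$ and lies in the lower half of~$\Pi$. Choose a base point on it, and lift the segment to~$\widetilde\SSS$. Since the lift crosses~$I_z$, there is a path in $\Pi$ which starts at the base point, runs along the segment, then runs upwards for a distance less than~$1/4$, and whose lift ends at~$z$. Consider the loop which follows this path, turns once round its endpoint, and comes back. Its monodromy generates the stabilizer of~$z$. As $z\in Z$ is arbitrary, the monodromy group of $\Pi\setminus\Lambda$ contains~$G_0$, and so is transitive. This proves (ii) for~$y$.

We can therefore fix $K$ so that (ii) holds outside a set of measure less than $\eta/2$. Next, the set of differences of points of $\Lambda$ is a finite union of translates of~$\Gamma$, and contains no non-zero vertical vector. So (i) holds once $m$ is large in terms of $y$ and~$K$, and we can fix $m$ so that (i) holds outside a set of measure less than $\eta/2$.
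\end{proof}

We now compare the fronts at heights $1$ and $\ell>1$. Put
\begin{displaymath}
\kappa(\omega;\ell,s)=h(\omega;\ell,s)\,h(\omega;1,s)^{-1},
\end{displaymath}
so that
\begin{equation}\label{eq4.1}
(T_{\ell,s}F)(\omega)=\kappa(\omega;\ell,s)\,(T_{1,s}F)(\omega).
\end{equation}
For $s\ge0$, the matrix $\kappa(\omega;\ell,s)$ is the monodromy of the boundary of the trapezium
\begin{displaymath}
\Delta(\ell,s)=\{(X,Y):1\le Y\le\ell,\ 0\le X\le sY\},
\end{displaymath}
where the sheets over the base point $(0,1)$ are numbered by means of the vertical segment from the origin.

\begin{lem}\label{lem4}
Let $\eta$, $K$ and $m$ be as in Lemma~\ref{lem3}. Suppose that $0<\delta\le1/m$, and put
\begin{equation}\label{eq4.2}
\ell=1+\delta
\quad\mbox{and}\quad
s_i=\frac{iK}{m\delta},
\quad i=0,1,\ldots,m.
\end{equation}
Then for all $\omega\in\Omega$ outside a set of measure less than~$\eta$, the permutations $\kappa(\omega;\ell,s_i)$, $i=1,\ldots,m$, generate a transitive group.
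\end{lem}

\begin{proof}
Since $g_\delta$ preserves~$\nu$, we may assume that $g_\delta\omega$ lies over~$\GGG$. By Lemma~\ref{lem1}, we may also assume that the boundaries of the trapezia $\Delta(\ell,s_i)$ avoid~$\Lambda$. The map $g_\delta$ takes $\Delta(\ell,s_i)$ to
\begin{displaymath}
\Delta_i=\left\{(X,Y):\frac{1}{\delta}\le Y\le\frac{1}{\delta}+1,\ 0\le X\le\frac{iK}{m}\,\delta Y\right\}.
\end{displaymath}
Here $1\le\delta Y\le1+\delta$. The slice $\Delta_i\setminus\Delta_{i-1}$ therefore has height~$1$, and its $X$-coordinates lie in an interval of length at most $K/m+K\delta\le2K/m$. By Lemma~\ref{lem3}(i), each slice contains at most one point of $g_\delta\Lambda$. It follows that the boundary loops of $\Delta_1,\ldots,\Delta_m$ generate the fundamental group of $\Delta_m\setminus g_\delta\Lambda$.

On the other hand, $\Delta_m$ contains a rectangle with horizontal side $K$ and vertical side~$1$. By Lemma~\ref{lem3}(ii), the monodromy group of $\Delta_m\setminus g_\delta\Lambda$ is transitive.
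\end{proof}

Note that the number $m$ of permutations does not depend on~$\delta$.

\section{Deriving a contradiction}\label{sec5}

Suppose that Case~B holds. Put $\eta=\beta^*/2b$, let $K$ and $m$ be given by Lemma~\ref{lem3}, and define
\begin{equation}\label{eq5.1}
c_1=\left(\frac{\beta^*}{2mb^3}\right)^{1/2}.
\end{equation}
These constants are fixed from now on.

Let $C>0$ be arbitrary. For almost every~$\omega$, the segment $[0,C]\times\{1\}$ avoids~$\Lambda$. Then so does the trapezium $\Delta(1+\delta,C)$ for all small~$\delta$, and in this case $F_{1+\delta,C}(\omega)=F_{1,C}(\omega)$. By bounded convergence, we can choose $\delta\in(0,1/m]$, depending on~$C$, such that the functions $F=F_{1,C}$ and $F'=F_{\ell,C}$, where $\ell=1+\delta$, satisfy
\begin{equation}\label{eq5.2}
\|F-F'\|\le\frac{c_1}{6}.
\end{equation}
Let $s_1,\ldots,s_m$ be given by \eqref{eq4.2}, and write $\kappa_i=\kappa(\,\cdot\,;\ell,s_i)$.

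Suppose that $\kappa_1(\omega),\ldots,\kappa_m(\omega)$ generate a transitive group, and let $w$ be a column of $F(\omega)$. Any two indices can be joined in at most $b-1$ steps by these permutations and their inverses. Hence any two entries of $w$ differ by at most $(b-1)\max_i|\kappa_i(\omega)w-w|$. Since the entries of $w$ have sum zero, we deduce on summing over the columns that
\begin{displaymath}
|F(\omega)|^2\le b^3\sum_{i=1}^m|\kappa_i(\omega)F(\omega)-F(\omega)|^2.
\end{displaymath}
By Lemma~\ref{lem4}, this holds outside a set of measure less than~$\eta$, and on that set we have $|F(\omega)|^2\le b$. Integrating and using Lemma~\ref{lem2}, we obtain
\begin{displaymath}
\beta^*\le\|F\|^2\le b\eta+b^3\sum_{i=1}^m\|\kappa_iF-F\|^2.
\end{displaymath}
As $b\eta=\beta^*/2$, it follows from \eqref{eq5.1} that there is an index $i$ with
\begin{equation}\label{eq5.3}
\|\kappa_iF-F\|\ge c_1.
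\end{equation}

Write $s=s_i$. Multiplication by $\kappa_i$ preserves norms, so \eqref{eq4.1} gives
\begin{align*}
\|\kappa_iF-F\|
&\le\|\kappa_i(F-T_{1,s}F)\|+\|T_{\ell,s}F-F\|\\
&\le\|T_{1,s}F-F\|+\|T_{\ell,s}F'-F'\|+2\|F-F'\|.
\end{align*}
In view of \eqref{eq5.2} and \eqref{eq5.3}, at least one of the following occurs.

\begin{caseone}
We have $\|T_{1,s}F-F\|\ge c_1/3$. Then Lemma~\ref{lem2} gives a decrease on the inner front, namely
\begin{displaymath}
\beta^*\le\beta(C)-\frac{c_1^2}{36}.
\end{displaymath}
\end{caseone}

\begin{casetwo}
We have $\|T_{\ell,s}F'-F'\|\ge c_1/3$. Then Lemma~\ref{lem2} gives a decrease on the outer front, namely
\begin{displaymath}
\beta^*\le\beta(C\ell^2)-\frac{c_1^2}{36}.
\end{displaymath}
\end{casetwo}

In either case, there exists $C'\ge C$ with $\beta(C')\ge\beta^*+c_1^2/36$. But $C$ is arbitrary and $c_1$ does not depend on~$C$. This contradicts the definition of~$\beta^*$. Hence Case~B is impossible, and
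\begin{equation}\label{eq5.4}
\lim_{C\to\infty}\beta(C)=0.
\end{equation}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec6}

We return to the surface~$\SSS$. For $J=[\theta,\theta+C/R^2]$, put
\begin{displaymath}
D(R,C;\theta)=\sum_{j=1}^b\left(\frac{V_j(R;J)}{|J|}-\frac{1}{b}\right)^2
\end{displaymath}
if the corresponding arc avoids~$\Lambda$, and $D(R,C;\theta)=1$ otherwise. In all cases we have $D(R,C;\theta)\le1$.

\begin{lem}\label{lem5}
For every $C>0$, we have
\begin{equation}\label{eq6.1}
\limsup_{R\to\infty}\frac{1}{|\Theta|}\int_\Theta D(R,C;\theta)\dd\theta\le N_0\beta(C).
\end{equation}
\end{lem}

\begin{proof}
Let $\OOO\subset\XXX^*$ be the open set of configurations for which $\Lambda$ avoids the segment $[0,C]\times\{1\}$. By Lemma~\ref{lem1}, we have $\mu(\OOO)=1$. For $\omega$ over~$\OOO$, number the lifts of this segment in any way. Let $a_{ij}(\omega)$ be the proportion of those $s\in[0,C]$ for which the ray from the origin to $(s,1)$, started in sheet~$j$, ends on the $i$-th lift. For $y\in\OOO$, put
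\begin{displaymath}
\Phi(y)=\sum_{\omega\text{ over }y}\ \sum_{i,j}\left(a_{ij}(\omega)-\frac{1}{b}\right)^2.
\end{displaymath}
The inner sum does not depend on the numbering, and equals $|F_{1,C}(\omega)|^2$ almost everywhere. Hence $\int\Phi\dd\mu=N_0\beta(C)$.

For a given $\omega$ over~$\OOO$, all but finitely many of these rays avoid $\Lambda\setminus\{0\}$. For such a ray, the lift on which it ends is unaffected by small changes in~$\omega$, in the ray and in the segment. By bounded convergence, $\Phi$ is continuous on~$\OOO$.

Suppose that $R_n\to\infty$ and $g_{R_n}r_{\theta_n}y_0\to y\in\OOO$. Label the covers $g_{R_n}r_{\theta_n}\SSS$ so that the geodesic from $x$ with direction $\theta_n$ starts in sheet~$1$. Along a subsequence they converge to some $\omega$ over~$y$. By \eqref{eq2.1} and the observation above, the visiting times divided by $|J|$ then converge to the numbers $a_{i1}(\omega)$. It follows that
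\begin{displaymath}
\limsup_{n\to\infty}D(R_n,C;\theta_n)\le\Phi(y).
\end{displaymath}

Now let $\chi:\XXX\to[0,1]$ be continuous with compact support in~$\OOO$. By compactness, we have
\begin{displaymath}
D(R,C;\theta)\le(\chi\Phi+1-\chi)(g_Rr_\theta y_0)+o(1)
\end{displaymath}
as $R\to\infty$, uniformly in~$\theta$. By Theorem~B, the left hand side of \eqref{eq6.1} is at most $N_0\beta(C)+1-\int\chi\dd\mu$. We can make $\int\chi\dd\mu$ arbitrarily close to~$1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We may assume that $\eps<1$. If $D(R,C;\theta)<(\eps/b)^2$, then the arc avoids $\Lambda$ and \eqref{eq1.2} holds. By \eqref{eq5.4}, we can choose $C_\eps$ such that
\begin{displaymath}
|\Theta|N_0\beta(C)<\frac{\eps^3}{2b^2}
\quad\mbox{for all }C\ge C_\eps.
\end{displaymath}
The theorem follows from Lemma~\ref{lem5} and Markov's inequality.
\end{proof}

\begin{remark}
As $C\to0$, the $\mu$-measure of the open set of configurations for which the triangle with vertices $(0,0)$, $(0,1)$ and $(C,1)$ meets $\Lambda$ only at the origin tends to~$1$. By Theorem~B, most arcs of length $C/R$ are therefore uncut when $C$ is small and $R$ is large. This justifies the claim made before Theorem~\ref{thm2} that the scale $1/R$ cannot be improved.
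\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Write $f=f_0\circ\pi+f_1$, where $f_0$ is the average of $f$ over the fibres of~$\pi$, counted with multiplicity. Both $f_0$ and $f_1$ are continuous, and $f_1$ has sum zero over every unbranched fibre. Theorem~A gives \eqref{eq1.1} for $f_0\circ\pi$, so it remains to show that the averages of $f_1$ tend to zero.

Fix $C$, and let $J=[\theta,\theta+C/R^2]$. Suppose that the corresponding arc avoids~$\Lambda$. Each of its $b$ lifts has length~$C/R$, so $f_1$ is constant on each lift up to an error $o(1)$ as $R\to\infty$, uniformly in~$\theta$. The $b$ constants can be taken to have sum zero. By the Cauchy--Schwarz inequality,
\begin{displaymath}
\left|\frac{1}{|J|}\int_Jf_1(x+Rv_\phi)\dd\phi\right|\le\bigl(bD(R,C;\theta)\bigr)^{1/2}\max|f_1|+o(1).
\end{displaymath}
This is trivially true also when the arc meets~$\Lambda$. Integrating over $\theta\in I$ and using Lemma~\ref{lem5}, we obtain
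\begin{displaymath}
\limsup_{R\to\infty}\left|\int_If_1(x+Rv_\theta)\dd\theta\right|\le|\Theta|\bigl(bN_0\beta(C)\bigr)^{1/2}\max|f_1|.
\end{displaymath}
By \eqref{eq5.4}, the right hand side tends to zero as $C\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec7}

This section is independent of the preceding ones. Seen from~$\SSS$, the wave fronts on $A\SSS$ are ellipses. The part of a test function that varies slowly along the rays is controlled by the uniformity of individual geodesics. The part that oscillates along the rays can have a large average over only a few ellipses.

The second principle goes back to Bourgain's circular maximal theorem~\cite{Bo} and Wolff's local smoothing estimates~\cite{Wo}. Circular maximal estimates were used in ergodic theory by Lacey~\cite{La}, and Lemma~\ref{lem6} below is a standard type of estimate in the theory of restricted projections; compare~\cite{GGM}.

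We identify a quadratic form with the vector $q\in\Rr^3$ for which its value at $v_\theta$ is $q\cdot\gamma(\theta)$, where
\begin{displaymath}
\gamma(\theta)=(1,\cos2\theta,\sin2\theta).
\end{displaymath}
We use the following rescaled form of the decoupling theorem of Bourgain and Demeter for the cone in~$\Rr^3$; see \cite[Theorem~1.2]{BD}.

\begin{theoremc}
Let $M\ge1$, and divide an interval $I$ of length at most $1$ into $O(M^{1/2})$ equal intervals $\tau$ of length at most $M^{-1/2}$. Suppose that the Fourier transform of $f_\tau\in L^6(\Rr^3)$ is supported within distance $1$ of the set
\begin{displaymath}
\{\xi\gamma(\theta):\theta\in\tau,\ M/2\le|\xi|\le2M\}.
\end{displaymath}
Then for every $\eps>0$,
\begin{displaymath}
\Bigl\|\sum_\tau f_\tau\Bigr\|_6\ll_\eps M^\eps\Bigl(\sum_\tau\|f_\tau\|_6^2\Bigr)^{1/2}.
\end{displaymath}
\end{theoremc}

\begin{lem}\label{lem6}
Let $|I|\le1$ and $M\ge1$. Suppose that $G(\theta,u)$ is measurable on $I\times\Rr$, that $|G|\le1$, and that for each $\theta$ the Fourier transform of $G(\theta,\cdot)$ is supported in the set $M/2\le|\xi|\le2M$. Put
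\begin{displaymath}
H(q)=\int_IG(\theta,q\cdot\gamma(\theta))\dd\theta.
\end{displaymath}
Then for every compact set $\KKK\subset\Rr^3$ and all $\eps,\eta>0$, the set $\{q\in\KKK:|H(q)|>\eta\}$ can be covered by $O_{\KKK,\eps,\eta}(M^{1+\eps})$ balls of radius~$1/M$.
\end{lem}

\begin{proof}
Choose a Schwartz function $\psi$ on $\Rr^3$ whose Fourier transform is supported in the unit ball, and such that $|\psi|\ge1$ within distance $1$ of~$\KKK$. With the intervals $\tau$ of Theorem~C, put
\begin{displaymath}
\psi_\theta(q)=\psi(q)G(\theta,q\cdot\gamma(\theta))
\quad\mbox{and}\quad
f_\tau=\int_\tau\psi_\theta\dd\theta.
\end{displaymath}
The Fourier transform of $\psi_\theta$ is supported within distance $1$ of the set of points $\xi\gamma(\theta)$ with $M/2\le|\xi|\le2M$. Hence $\psi_\theta$ and $\psi_{\theta'}$ are orthogonal in $L^2(\Rr^3)$ unless $|\theta-\theta'|\ll1/M$. Since $\|\psi_\theta\|_2\ll1$ and $\|\psi_\theta\|_\infty\ll1$, we have
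\begin{displaymath}
\|f_\tau\|_2^2\ll M^{-3/2}
\quad\mbox{and}\quad
\|f_\tau\|_\infty\ll M^{-1/2},
\end{displaymath}
so that $\|f_\tau\|_6^6\ll M^{-7/2}$. Theorem~C now gives
\begin{equation}\label{eq7.1}
\|\psi H\|_6^6\ll M^\eps\bigl(M^{1/2}M^{-7/6}\bigr)^3=M^{-2+\eps}.
\end{equation}

By Bernstein's inequality, we have $|\nabla H|\ll M$. Take a maximal $(1/M)$-separated subset of $\{q\in\KKK:|H(q)|>\eta\}$. Its points are the centres of disjoint balls of radius $\gg_\eta1/M$ on which $|\psi H|>\eta/2$. By \eqref{eq7.1}, there are $O(M^{1+\eps})$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $Q\in\Rr^3$ represent the form $A^TA$. The wave front of radius $R$ on $A\SSS$ consists of the points
\begin{displaymath}
x+R\,(Q\cdot\gamma(\theta))^{-1/2}v_\theta,
\quad\theta\in\Theta,
\end{displaymath}
of~$\SSS$. The angle on $A\SSS$ is a smooth function of $\theta$ with positive derivative. As all intervals of directions are tested in \eqref{eq1.1}, we may use $\theta$ in its place. It is enough to test countably many Lipschitz functions $f$ with integral zero, and countably many intervals $I$ of length at most~$1$.

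Fix such $f$ and~$I$, and write $f(\theta,r)=f(x+rv_\theta)$. This function is bounded, and Lipschitz in~$r$ uniformly in~$\theta$. By~\cite{KMS}, the flow in almost every direction is uniquely ergodic. Hence
\begin{equation}\label{eq7.2}
e(\theta,t)=\sup_{r\ge0}\left|\frac{1}{t}\int_r^{r+t}f(\theta,r')\dd r'\right|\to0
\quad\mbox{as }t\to\infty
\end{equation}
for almost every~$\theta$.

Let $\KKK$ be a compact set of positive definite forms. For $q\in\KKK$ and $N$ a power of~$2$, put
\begin{displaymath}
H_N(q)=\int_If\bigl(\theta,N(q\cdot\gamma(\theta))^{-1/2}\bigr)\dd\theta.
\end{displaymath}
We claim that for all $\eps,\eta>0$, the set
\begin{equation}\label{eq7.3}
\{q\in\KKK:|H_N(q)|>\eta\}
\end{equation}
can be covered by $O(N^{1+\eps})$ balls of radius~$1/N$, with an implied constant independent of~$N$.

Let $\chi$ be a smooth function with compact support in $(0,\infty)$ which equals $1$ at all the values $q\cdot\gamma(\theta)$ with $q\in\KKK$. Put
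\begin{displaymath}
G(\theta,u)=\chi(u)f(\theta,Nu^{-1/2}).
\end{displaymath}
Then $G$ is bounded, and Lipschitz in $u$ with constant $O(N)$. Let $\phi$ be a Schwartz function on $\Rr$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$, and write $\phi_M(u)=M\phi(Mu)$. Let $B$ be a large power of~$2$, and assume that $N\ge B$. With convolution in the variable~$u$, we have
\begin{equation}\label{eq7.4}
G=G*\phi_{N/B}+\sum_MG*(\phi_M-\phi_{M/2})+(G-G*\phi_{BN}),
\end{equation}
where $M$ runs over the powers of $2$ with $N/B<M\le BN$. The last term is $O(1/B)$ by the Lipschitz bound.

To estimate the first term, we change the variable of integration to $r=Nu^{-1/2}$. Every value of $G*\phi_{N/B}$ then takes the form $\int f(\theta,r)w(r)\dd r$, where $w$ is smooth with compact support in $(0,\infty)$. The derivative of $u$ with respect to $r$ has order $1/N$ on this support, and so
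\begin{displaymath}
\int|w(r)|\dd r\ll1
\quad\mbox{and}\quad
\int|w'(r)|\dd r\ll\frac{1}{B}+\frac{1}{N}\ll\frac{1}{B}.
\end{displaymath}
Replacing $f(\theta,r)$ by its average over $[r,r+B^{1/2}]$ therefore changes the integral by $O(B^{-1/2})$, and we obtain
\begin{displaymath}
|G*\phi_{N/B}|\ll e(\theta,B^{1/2})+B^{-1/2}.
\end{displaymath}
By \eqref{eq7.2} and bounded convergence, we can fix $B$ such that the first and last terms of \eqref{eq7.4} together contribute less than $\eta/2$ to $H_N(q)$, for all $q\in\KKK$ and all $N\ge B$.

At every point of the set \eqref{eq7.3}, one of the $2\log_2B$ remaining terms must then contribute more than $\eta/(4\log_2B)$ in absolute value. Up to a constant factor, each of these terms satisfies the hypotheses of Lemma~\ref{lem6}, with $M$ comparable to~$N$. This proves the claim.

Finally, suppose that the wave fronts for the form $Q$ are not uniformly distributed. Given $R$, let $N$ be the power of $2$ with $N\le R<2N$. The integral over the front of radius $R$ is $H_N((N/R)^2Q)$. Hence for some choice of $f$, $I$, $\KKK$ and $\eta$ from countable families, a multiple of $Q$ belongs to the set \eqref{eq7.3} for infinitely many~$N$. The map which rescales a form to have determinant $1$ is Lipschitz on~$\KKK$. The image of \eqref{eq7.3} under this map is therefore covered by $O(N^{1+\eps})$ sets of diameter $O(1/N)$. The series
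\begin{displaymath}
\sum_NN^{1+\eps}N^{-1-2\eps},
\end{displaymath}
taken over the powers of~$2$, converges. So the forms that belong to infinitely many of these images make up a set of Hausdorff dimension at most $1+2\eps$. Since $\eps>0$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
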